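\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{repeattheorem}[1]
  {\medskip\noindent\textbf{Theorem~\ref{#1}.}\ \itshape}{\par\medskip}

\DeclareMathOperator{\polylog}{polylog}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\title{Sublinear Two-Point Shortest Path Queries in a Polygonal Domain\\
  Using Near-Quadratic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We give a data structure that reports the exact length of a Euclidean
  shortest path between any two query points in a polygonal domain with $n$
  vertices and any number of holes. For any $1\le b\le n$ and any fixed
  $\eps>0$, it uses $O(n^2b^{6+\eps}\log^2 n)$ space and answers a query in
  $O((n/b)\polylog n)$ time. Hence $O(n^2\polylog n)$ space suffices for
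  sublinear queries, and $O(n^{2+\eps})$ space suffices for queries in
  $O(n^{1-\delta})$ time, for some $\delta>0$. The best space bound that we
  know of for sublinear queries was $O(n^{5+\eps})$, and dates from 1999. Our
  main tool is a cutting of the two-parameter family of shortest paths that
  join two fixed geodesics. We store only the topology of this cutting, and we
  show that this is enough to find the few cells that matter to a query.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $P$ be a \emph{polygonal domain}: a closed, connected polygon with $n$
vertices and $h$ holes. The \emph{geodesic distance} $d(s,t)$ between two points
of $P$ is the length of a shortest path in $P$ that joins them. In the
\emph{two-point query problem} we have to store $P$ so that $d(s,t)$ can be
found quickly for arbitrary points $s,t\in P$. Without any preprocessing, a
query takes $O(n\log n)$ time~\cite{hs}. We study how much space is needed to
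answer every query in sublinear time.

\subparagraph{Related work.} If $s$ is fixed, its \emph{shortest path map} has
linear size and answers queries in $O(\log n)$ time~\cite{hs}. If $P$ has no
holes, the same bounds are possible for two-point queries~\cite{gh}. Distances
can also be approximated quickly using near-linear space~\cite{thorup}.

Exact queries in the presence of holes are far more expensive. Chiang and
Mitchell~\cite{cm} obtain $O(\log n)$ query time with $O(n^{11})$ space, and
$O(n^{1-\delta}\log n)$ query time with $O(n^{5+10\delta+\eps})$ space. De Berg,
Miltzow, and Staals~\cite{bms} reduce the first space bound to $O(n^{10+\eps})$.
They also reduce the second one to $O(n^{5+4\delta+\eps})$, at the price of one
more logarithmic factor per query. Recently, Wang~\cite{wang} proved new bounds
on the shortest path map equivalence decompositions that Chiang and Mitchell use
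for fast queries, and applied them to two-point queries. Smaller structures
exist if the query points must lie on the boundary of $P$~\cite{bo,bms}.

With roughly quadratic space, only input-sensitive query times are known. The
query time of Chen, Daescu, and Klenk~\cite{cdk} grows with the number of
vertices that the query points see, and that of Guo, Maheshwari, and
Sack~\cite{gms} is $O(h\log n)$. In the worst case neither is faster than
starting from scratch. Whether sublinear queries are possible with quadratic, or
even subquadratic, space has been open since the work of Chiang and Mitchell;
see~\cite{cm,gms,mitchell}. To our knowledge, no earlier structure achieves them
with $o(n^5)$ space.

\subparagraph{Our results.} We answer the question for quadratic space
affirmatively, up to polylogarithmic factors. For every constant $c$ we obtain
$O(n/\log^c n)$ query time with $O(n^2\polylog n)$ space. More generally, for
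every $0<\delta\le1$ we obtain $O(n^{1-\delta}\polylog n)$ query time with
$O(n^{2+6\delta+\eps})$ space. This is polynomially less space than both
trade-offs above, for every $\delta$. With $O(n^{5+\eps})$ space, where those
trade-offs only just become sublinear, our queries take $O(\sqrt n)$ time.

We do not obtain subquadratic space, and we give a reason to think that
polynomially sublinear queries may be impossible there. Two-point queries can
decide whether a line passes through a point of a given $n\times n$ Cartesian
product. So $O(n^2)$ space and $O(n^{1-\delta})$ query time would beat the
standard range searching trade-off on such point sets.

Our approach comes from the work of Agarwal, Arge, and Staals~\cite{aas18} on
dynamic nearest neighbor searching in a simple polygon. They place sites and
queries on opposite sides of a separator, and use a random sample to build a
cutting whose cells are pseudo-trapezoids. The cells may have high geometric
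complexity, so only their topology is stored, and distance queries stand in for
the missing geometry. We apply this idea to a space of paths instead of a space
of points. We also use shortest path separators, as Thorup~\cite{thorup} does for
approximate queries. The use of cuttings to filter pairs of first and last
vertices before a lower envelope query is due to de Berg et al.~\cite{bms}.

\section{An overview of the approach}
\label{sec:overview}

We work on a real RAM that finds the roots of a constant-degree polynomial in
constant time. We write $|pq|$ for the Euclidean distance, and $\eps>0$ for an
arbitrarily small constant.

We assume that the query $(s,t)$ is \emph{generic}, that is, that it avoids
finitely many algebraic hypersurfaces determined by the data structure. This is
no restriction. Each decision in a query is the sign of a constant-degree
algebraic function of $(s,t)$, so we can perturb $s$ and $t$ symbolically into
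the interior of $P$. The result is a continuous expression in $(s,t)$, and $d$ is
continuous, so the expression is also correct at the original points. For a
generic query, neither point is on a line through two vertices. Moreover, if $s$
does not see $t$, then all shortest paths between them have the same first
vertex $u^*$ and the same last vertex $v^*$, because the functions
$|su|+d(u,v)+|vt|$ differ for different pairs $(u,v)$.

We break ties between shortest paths consistently. Fix a triangulation, number
its vertices, open edges, and open triangles, and give the $i^\text{th}$ of
these cells cost $2^i$. Among all shortest paths between two points, the
\emph{canonical} one minimizes the total cost of the cells that it meets. A
shortest path meets each cell in a connected set, so subpaths of canonical paths
are canonical. Therefore \emph{two canonical paths intersect in a connected
set}, possibly empty.

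\subparagraph{Tools.} We store the shortest path map of every vertex~\cite{hs},
and a structure for ray shooting in $O(\log n)$ time~\cite{cw}. This takes
$O(n^2)$ space. In $O(\log n)$ time we can then test whether $s$ sees $t$, or
\emph{probe} a vertex $z$, that is, compute $d(s,z)+d(z,t)$. A probe gives an
upper bound on $d(s,t)$, which is tight if $z$ lies on a shortest path. We also
use the following theorem of Agarwal, Aronov, and Sharir~\cite{aas97}: the lower
envelope of $k$ partially defined trivariate algebraic functions of constant
description complexity can be stored in $O(k^{3+\eps})$ space, so that it can be
evaluated at any point in $O(\log^2k)$ time.

\subparagraph{The general approach.} We cut $P$ into $O(b)$ pieces, each with
$O(n/b)$ vertices and bounded by $O(1)$ shortest paths. A query can afford to
probe all vertices of the two pieces that contain $s$ and $t$. If this does not
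find the shortest path, then that path leaves the first piece straight from $s$,
at some point $x$, and enters the second piece straight towards $t$, at some
point $y$. Its middle part thus belongs to a fixed family of paths with only two
parameters $(x,y)$. We describe this reduction in Section~\ref{sec:channels}.

In the $(x,y)$-plane, each vertex has a curve that separates the paths passing
to its left from those passing to its right. These curves can be complicated,
but any two of them swap order only $O(1)$ times. A random sample of them
therefore gives about $(n/b)^2$ pseudo-trapezoids, in each of which a path can
start and end in only $O(b^2)$ ways (Section~\ref{sec:cutting}). We spend
$O(b^{6+\eps})$ space on each pseudo-trapezoid to find the best of these ways in
polylogarithmic time (Section~\ref{sec:candidates}).

What remains is to select about $n/b$ pseudo-trapezoids, one of which contains
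the unknown point $(x,y)$. The shortest paths from $s$ to the sampled vertices
cannot cross the path that we are looking for. In Section~\ref{sec:query} we show
that this lets us make the selection without evaluating a single curve. In
Section~\ref{sec:together} we combine the parts into the following result.

\begin{theorem}
  \label{thm:main}
  Let $P$ be a polygonal domain with $n$ vertices, and let $1\le b\le n$. There
  is a data structure of size $O(n^2b^{6+\eps}\log^2n)$ that reports $d(s,t)$
  for any $s,t\in P$ in $O((n/b)\polylog n)$ worst-case time. A shortest path
  can be reported in additional time linear in its number of edges. The data
  structure can be built in expected polynomial time.
\end{theorem}

Section~\ref{sec:barrier} contains the reduction from line queries in a
Cartesian product.

\section{Pieces and channels}
\label{sec:channels}

\subparagraph{Pieces.} The canonical paths from one fixed vertex to all other
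vertices form a plane tree $T$. We extend $T\cup\partial P$ to a triangulation
of $P$, whose triangles we call \emph{free}. We also triangulate the holes and
the outer face, using curves if necessary, and get a triangulation of the
sphere. The duals of the edges not in $T$ form a spanning tree $T^*$ on the
triangles, of maximum degree three.

Let $r=\lceil n/b\rceil$. A tree with $O(n)$ nodes and maximum degree three can
be partitioned into $O(n/r)$ subtrees with at most $r$ nodes each, so that at
most three edges leave any subtree~\cite{frederickson}. We apply this to $T^*$.
A \emph{piece} $R$ is the union of the triangles in one subtree. Its \emph{cut
edges} are the duals of the edges that leave the subtree. There are $O(b)$
pieces.

\begin{lemma}
  \label{lem:pieces}
  Every edge of $\partial R$ is a cut edge of $R$, or lies on the path in $T$
  from the root to an endpoint of a cut edge of $R$.
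\end{lemma}

\begin{proof}
  An edge $e$ of $\partial R$ that is not in $T$ is a cut edge. If $e\in T$,
  the path in $T^*$ between the two triangles incident to $e$ leaves $R$ through
  some cut edge $f$. By planar duality, $e$ lies on the cycle that $f$ forms
  with $T$.
\end{proof}

Let $s\in P$ lie in piece $R$. Follow every ray from $s$ until it first meets
$\partial R$ or $\partial P$. Apart from finitely many points, the parts of
$\partial R$ that are reached form $O(r)$ disjoint open segments, each within one
edge. We call them the \emph{exits} of $s$. A rotational sweep over the edges of
the free triangles in $R$ finds them in $O(r\log n)$ time.

\subparagraph{Channels.} Fix two pieces $R$ and $R'$, possibly equal. Let $K$
consist of their cut edges that lie in $P$, and of the paths in $T$ from the
root to the endpoints of all their cut edges. Then $K$ is a connected plane
graph in $P$. By Lemma~\ref{lem:pieces} it contains every edge of $\partial R$
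and $\partial R'$ that lies in $P$. We split $K$ at the root, at the endpoints
of the cut edges, and at the vertices of degree other than two. This gives $O(1)$
\emph{branches}, each of which is a canonical path. If one edge of a branch lies
on $\partial R$ then the whole branch does, with $R$ on the same side
throughout. The same holds for $R'$.

Cutting the sphere along $K$ produces $O(1)$ triangulated closed disks, the
\emph{faces}. Choose a branch $\alpha$ on $\partial R$, and take a copy of the
face on the side of $\alpha$ away from $R$. Along every other side of this copy,
glue a fresh copy of the neighboring face. Continue from the unglued sides of
the new copies, for $L$ rounds in total, where $L$ is a sufficiently large
constant. The copies form a tree, so their union is a disk. Finally, choose a
side $\beta$ of some copy that leads away from the first copy, lies over a
branch of $\partial R'$, and has $R'$ beyond it. Discard everything glued beyond
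$\beta$. The resulting disk $\Sigma$ is a \emph{channel} from $R$ to $R'$. There
are $O(1)$ such channels, and each has $O(n)$ vertices.

We picture $\Sigma$ with $\alpha$ at the bottom and $\beta$ at the top, and
order the points of both from left to right. The \emph{free space} of $\Sigma$
is the preimage of $P$. It is connected and contains $\partial\Sigma$. All paths
in $\Sigma$ stay in the free space, and so they project to paths of the same
length in $P$. Let $D$ be the resulting distance. Shortest paths in $\Sigma$
bend only at vertices, and we define canonical paths in $\Sigma$ as we did in
$P$. We use the same name for a point of $\Sigma$ and its projection.

For $x$ and $y$ in the relative interiors of $\alpha$ and $\beta$, let
$\gamma(x,y)$ be the canonical path between them in $\Sigma$. It is
\emph{proper} if $x$ and $y$ are not vertices, it contains a vertex, and it
meets $\alpha\cup\beta$ only in its endpoints.

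Call a generic query with $s\in R$ and $t\in R'$ \emph{hard} if $s$ does not see
$t$, and no shortest path between them contains a vertex of $R$ or $R'$. In that
case $u^*\notin R$. So the segment $su^*$ has a first point $x^*$ on
$\partial R$. This point lies in an exit of $s$, and the segment leaves $R$
there transversally. We define $y^*$ in the same way for $tv^*$ and $R'$.

\begin{lemma}
  \label{lem:lift}
  For every hard query there is a channel from $R$ to $R'$ such that
  $x^*\in\alpha$, $y^*\in\beta$, and
  \[ d(s,t)=|sx^*|+D(x^*,y^*)+|y^*t|. \]
  In this channel $\gamma^*=\gamma(x^*,y^*)$ is proper, and its first and last
  vertices are copies of $u^*$ and $v^*$.
\end{lemma}

\begin{proof}
  Let $\pi$ be the canonical path from $s$ to $t$ in $P$, and let $\alpha$ and
  $\beta$ be the branches containing $x^*$ and $y^*$. The path $\pi$ meets every
  branch in a connected set. In particular, it meets $\alpha$ only in $x^*$ and
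  $\beta$ only in $y^*$. It also follows that the part of $\pi$ between these
  points splits into $O(1)$ subpaths, each of which runs through one face or
  along one branch. Assign a subpath of the second kind to either side of its
  branch.

  At the common endpoint of two consecutive subpaths, we can get from the face
  of the first to the face of the second by crossing $O(1)$ branches that
  contain this point. None of these is $\alpha$ or $\beta$. Each crossing moves
  to a parent or a child in the tree of copies. So for $L$ large enough, the
  part of $\pi$ from $x^*$ to $y^*$ lifts to a channel. This proves the
  equation, since $D$ is never smaller than $d$.

  By the equation, $\gamma^*$ extends to a shortest path from $s$ to $t$, so its
  first and last vertices project to $u^*$ and $v^*$. Suppose that it met
  $\alpha$ in a second point. As $\alpha$ is a shortest path, we could follow
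  $\alpha$ to that point instead, and get a shortest path from $s$ to $t$ that
  bends at $x^*$. This is impossible. The argument for $\beta$ is the same.
\end{proof}

We say that such a channel \emph{carries} the query. In the next three sections
we fix one channel $\Sigma$.

\section{An implicit cutting of the paths in a channel}
\label{sec:cutting}

\subsection{Ordering the vertices}

Paths may touch $\partial\Sigma$. To give them two well-defined sides, we
surround $\Sigma$ by a collar, and extend every path $\gamma(x,y)$ radially
through the collar at both ends. Each extended path splits the enlarged disk into
a connected left side and a connected right side, neither of which includes the
path. Two extended paths still intersect in a connected set. For a vertex $z$ of
$\Sigma$, let $\sigma_z(x,y)$ be $+1$ if $z$ is left of $\gamma(x,y)$, $0$ if it
is on the path, and $-1$ if it is right of it.

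\begin{lemma}
  \label{lem:monotone}
  If $x\le x'$ and $y\le y'$, then $\sigma_z(x,y)\le\sigma_z(x',y')$.
\end{lemma}

\begin{proof}
  Let $\gamma$ and $\gamma'$ be the two extended paths. Since
  $\gamma\cap\gamma'$ is connected, each component of $\gamma'\setminus\gamma$
  contains an endpoint of $\gamma'$, and so lies right of $\gamma$. Hence the
  left side of $\gamma$ avoids $\gamma'$, and is contained in the left side of
  $\gamma'$. Symmetrically, the right side of $\gamma'$ is contained in the
  right side of $\gamma$.
\end{proof}

Each vertex $z$ has two \emph{tests}, namely $\sigma_z\ge0$ and $\sigma_z\ge1$.
Together they determine $\sigma_z$. By Lemma~\ref{lem:monotone}, for fixed $x$
the points $y$ at which a test holds form a suffix of $\beta$. We say that test
$p$ is \emph{strictly below} test $q$ at $x$ if there is a $y$ such that $p$
holds at $(x,y)$ and $q$ fails. For each $x$ this orders the tests, with ties.

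The next lemma is the reason that a small cutting exists. It is a form of the
duality between points and pseudo-lines~\cite{as}, for paths that may overlap
each other and pass through the points.

\begin{lemma}
  \label{lem:alternate}
  There are no tests $p,q$ and points $x_1<x_2<x_3<x_4$ such that $p$ is
  strictly below $q$ at $x_1$ and $x_3$, and $q$ is strictly below $p$ at $x_2$
  and $x_4$.
\end{lemma}

\begin{proof}
  Suppose otherwise, and choose a witness $y_i$ for each $x_i$. One of the two
  tests holds at $(x_i,y_i)$ and fails at $(x_{i+1},y_{i+1})$. So
  Lemma~\ref{lem:monotone} gives $y_1>y_2>y_3>y_4$. Let $\gamma_i$ be the
  extension of $\gamma(x_i,y_i)$, and let $z$ and $z'$ be the vertices of $p$
  and $q$.

  Assume first that $p$ is the test $\sigma_z\ge1$. Then $z$ is left of
  $\gamma_1$ and $\gamma_3$, but not left of $\gamma_2$. Whichever test $q$ is,
  $z'$ is left of neither $\gamma_1$ nor $\gamma_3$, and is not right of
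  $\gamma_2$.

  The endpoints of $\gamma_1$ and $\gamma_3$ interleave, and their intersection
  is connected. So $\gamma_1\cup\gamma_3$ is a tree with four leaves that cuts
  the disk into a left, a right, a bottom, and a top region. The left region
  $\Lambda$ consists of the points left of both paths. The set $\Gamma$ of
  points left of neither path is the closure of the right region together with
  $\gamma_1\cap\gamma_3$. Both sets are connected, $z\in\Lambda$, and
  $z'\in\Gamma$.

  If $\gamma_2$ avoided $\Lambda$, all of $\Lambda$ would be left of $\gamma_2$.
  So $\gamma_2$ has a point $w\in\Lambda$. It starts right of $\gamma_1$, so it
  meets $\gamma_1$ before $w$. As $\gamma_1\cap\gamma_2$ is connected,
  $\gamma_2$ stays left of $\gamma_1$ from $w$ onward. Similarly, $\gamma_2$
  ends right of $\gamma_3$, so it meets $\gamma_3$ after $w$, and stays left of
  $\gamma_3$ up to $w$. Thus $\gamma_2$ avoids $\Gamma$. But then all of
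  $\Gamma$, including $z'$, is right of $\gamma_2$, a contradiction.

  If $p$ is the test $\sigma_z\ge0$, we apply the same argument to
  $\gamma_2,\gamma_3,\gamma_4$, with left and right exchanged.
\end{proof}

The tests are semi-algebraic, so $\alpha$ splits into finitely many intervals on
each of which their order is constant. Here an interval may be open or closed at
either end, and may be a single point. We break ties arbitrarily in the first
interval, and in each later interval we break them as in the preceding one. This
gives a total order $\prec_x$ for every $x$, with two properties:
\begin{enumerate}
\item[(O1)] The tests that hold at $(x,y)$ form a prefix of $\prec_x$.
\item[(O2)] As $x$ moves along $\alpha$, any two tests swap at most three times.
\end{enumerate}
For (O2), Lemma~\ref{lem:alternate} allows two swaps, and the initial tie
accounts for at most one more.

\subsection{Pseudo-trapezoids}

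We sample each test independently with probability $\min\{1,(c\log n)/b\}$, for
a sufficiently large constant $c$. We add two sentinels to the sample: one that
always holds and comes first, and one that never holds and comes last. Let $m$
be the size of the sample.

A \emph{pseudo-trapezoid} is a triple $\nabla=(p,q,X)$. Here $X$ is a maximal
interval of $\alpha$ on which the sampled tests $p\prec_xq$ are consecutive in
the sample, and on which the set of sampled tests preceding $p$ does not change.
We call $p$ the \emph{floor} and $q$ the \emph{ceiling}. We write
$(x,y)\in\nabla$ if $x\in X$, $p$ holds at $(x,y)$, and $q$ fails there. Any
other test \emph{conflicts} with $\nabla$, unless it precedes $p$ throughout $X$
or follows $q$ throughout $X$. By (O1), a test that does not conflict with
$\nabla$ has the same outcome at all points of $\nabla$.

\begin{lemma}
  \label{lem:cutting}
  There are $O(m^2)$ pseudo-trapezoids. With probability at least $1/2$, we have
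  $m=O((n/b)\log n)$, and at most $b$ tests conflict with any pseudo-trapezoid.
\end{lemma}

\begin{proof}
  A pseudo-trapezoid begins at the left end of $\alpha$, or where its floor or
  ceiling swaps with a sampled test. By (O2) there are $O(m^2)$ such swaps, and
  each accounts for at most four pseudo-trapezoids.

  There are $O(n^2)$ swaps among all tests, so there are $O(n^6)$ triples
  $(p,q,X)$ that could be a pseudo-trapezoid of some sample. A triple is one
  only if none of its conflicting tests is sampled. If there are more than $b$
  of those, this has probability at most $n^{-c}$. The claim follows from the
  union bound and Markov's inequality.
\end{proof}

We fix a sample with these properties. Our implicit representation of the
cutting stores two things for each pair of sampled tests: the at most three
places where they swap, and the sorted list of pseudo-trapezoids that have this
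floor and ceiling. It has size $O(m^2)$. We never store the curves that bound
the pseudo-trapezoids, and we need no bound on their complexity.

\subsection{The candidates of a pseudo-trapezoid}

Consider a proper path $\gamma(x,y)$ with first vertex $u$ and last vertex $v$.
Let $e$ be the edge of $\alpha$ that contains $x$. In the plane, take the
vertices of $P$ inside the triangle spanned by $u$ and $e$, and project them
from $u$ onto $e$. They cut $e$ into open segments. Let $I$ be the one
containing $x$. For all $x'\in I$, the segments $x'u$ cross the same sequence of
triangulation edges. So they all lie in $P$, and they all lift to paths in
$\Sigma$ from $x'$ to $u$. Define $J\subset\beta$ in the same way from $y$ and
$v$. We call $(u,I,v,J)$ the \emph{candidate} of the path. The candidates of
$\nabla$ are those of all proper paths $\gamma(x,y)$ with $(x,y)\in\nabla$.

\begin{lemma}
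  \label{lem:few}
  A pseudo-trapezoid has $O(b^2)$ candidates, with at most $b+2$ different last
  vertices.
\end{lemma}

\begin{proof}
  Let $C$ be the set of tests that conflict with $\nabla$. For
  $(x,y)\in\nabla$, the vector of all signs $\sigma_z(x,y)$ is determined by the
  tests in $C$ that hold, and these form a prefix of $C$ under $\prec_x$. By
  (O2), the changes in the order of $C$ can be carried out by $O(b^2)$ adjacent
  transpositions. Each transposition creates one new prefix. So there are
  $O(b^2)$ sign vectors in $\nabla$.

  A sign vector determines which vertices lie on the path. The first and last
  vertices are the two of these that are farthest apart, which leaves at most two
  choices for $(u,v)$. We claim that the sign vector and $u$ determine $I$.

  Take two proper paths $\gamma$ and $\gamma'$ with the same signs and the same
  first vertex $u$, starting at $x<x'$. The segments $xu$ and $x'u$ and the part
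  of $\alpha$ from $x$ to $x'$ bound a closed disk $\Delta\subset\Sigma$. The
  paths are simple, their intersection is connected, and they do not return to
  $\alpha$. So after $u$ neither of them meets $\partial\Delta$ again. As they
  end on $\beta$, neither enters $\Delta$. Any vertex in $\Delta$ other than $u$
  would therefore be right of $\gamma$ and left of $\gamma'$, so there is no
  such vertex. In particular $x$ and $x'$ lie on the same edge. Since
  $\partial\Delta$ is in the free space, a non-free triangle that meets the
  interior of $\Delta$ would lie in $\Delta$ together with its vertices, which
  is impossible. So $\Delta$ projects onto the Euclidean triangle $xux'$, and
  that triangle contains no vertex but $u$. This proves the claim. The same
  argument applies to $J$, and the first bound follows.

  At most $b$ vertices have a test in $C$. Any other vertex has constant sign
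  on $\nabla$. If it is the last vertex of some path, it thus belongs to the set
  $Z$ of vertices that lie on all paths of $\nabla$. It must then be one of the
  two members of $Z$ that are farthest apart.
\end{proof}

\section{Searching among candidates}
\label{sec:candidates}

Let $X$ be an open subsegment of an exit of $s$ on $\alpha$, and let $Y$ be an
exit of $t$ on $\beta$. A candidate $(u,I,v,J)$ is \emph{$X$-valid} if the
segment $su$ meets $I\cap X$, and \emph{$Y$-valid} if $tv$ meets $J\cap Y$. If it
is both, then $s$ sees $u$ and $t$ sees $v$. Its \emph{value}
$|su|+d(u,v)+|vt|$ is then the length of a path in $P$. In this section we show
how to find the valid candidate of least value. We start with the usual filtering
step of multi-level range searching.

\begin{lemma}
  \label{lem:filter}
  Suppose that each of $N$ items has a semi-algebraic region of constant
  complexity in the plane. There is a family of subsets $C$ of the items, with
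  $\sum_C|C|^{2+\eps}=O(N^{2+\eps})$, such that the items whose regions contain
  any given point form the union of $O(\log N)$ of these subsets. They can be
  found in $O(\log N)$ time, using $O(N^{2+\eps})$ space.
\end{lemma}

\begin{proof}
  Let $\rho$ be a large constant. The vertical decomposition of a random sample
  cuts the plane into $O(\rho^2\log^2\rho)$ cells of constant complexity, each
  crossed by at most $N/\rho$ regions~\cite{cs,sa}. For each cell we form the
  subset of items whose regions contain it, and we recurse on those that cross
  it. The sum and the space both satisfy
  $S(N)\le O(\rho^2\log^2\rho)\,(N^{2+\eps}+S(N/\rho))$. For $\rho$ large enough
  this solves to $O(N^{2+\eps})$. A query follows one path in the recursion.
\end{proof}

The values are functions of four variables. The next lemma reduces their
minimization to envelopes of functions of three variables.

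\begin{lemma}
  \label{lem:envelope}
  Let $f_i(s,t)=|su_i|+c_i+|v_it|$ for $1\le i\le k$. With $O(k^{4+\eps})$ space
  we can find the smallest $f_i(s,t)$ for a generic query in $O(\log^4k)$ time.
\end{lemma}

\begin{proof}
  Fix $i$, and write $t=v_i+\lambda\omega$ with $\omega$ a unit vector and
  $\lambda\ge0$. By the triangle inequality, $f_j-f_i$ is non-increasing in
  $\lambda$. Let $h_{ij}(s,\omega)$ be the infimum of the $\lambda$ for which
  $f_j<f_i$, and leave it undefined if there are none. This is a trivariate
  function with $O(1)$ algebraic pieces of constant complexity. For a set $B$ of
  indices, some $j\in B$ has $f_j(s,t)<f_i(s,t)$ if and only if
  $|v_it|>\min_{j\in B}h_{ij}(s,\omega)$. We can test this in $O(\log^2k)$ time
  with $O(|B|^{3+\eps})$ space~\cite{aas97}.

  Arrange the functions in random order, and build a balanced tree on this
  order. For every $i$ and every node of the tree, we store the above structure
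  for the set $B$ of leaves below the node. This takes $O(k^{4+\eps})$ space.
  Given $i$, we can now find the first later function that is smaller than $f_i$
  at $(s,t)$ in $O(\log^3k)$ time. We start at the first function, and repeat
  this step until it fails.

  The functions visited are the prefix minima of the sequence. For a fixed
  ranking of the values there are $O(\log k)$ of them, except with probability
  $k^{-c}$ for any constant $c$ that we choose. The $O(k^2)$ surfaces $f_i=f_j$
  in $\R^4$ allow only $O(k^8)$ rankings. So some order has $O(\log k)$ prefix
  minima for all queries, and we use that order.
\end{proof}

\begin{lemma}
  \label{lem:block}
  The candidates of a pseudo-trapezoid can be stored in $O(b^{6+\eps})$ space so
  that in $O(\polylog n)$ time we can find (i) an $X$-valid candidate, and (ii)
  the least value of a candidate that is both $X$-valid and $Y$-valid, or report
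  that there is none.
\end{lemma}

\begin{proof}
  Let there be $N$ candidates with $k$ different last vertices. For (i) we group
  them by the edge $e$ that contains $I$, and search the group whose edge
  contains $X$. The line through $e$ separates $s$ from all first vertices in
  this group. Hence $su$ meets $I$ if and only if $s$ is on the correct sides of
  the two lines through $u$ and the endpoints of $I$. Similarly, $su$ meets $X$
  if and only if $u$ is on the correct sides of the two lines through $s$ and the
  endpoints of $X$. Each of these four conditions says that a point, namely $s$
  or the dual of a query line, lies in a constant complexity region that belongs
  to the candidate. So four nested applications of Lemma~\ref{lem:filter} give
  the $X$-valid candidates as a union of $O(\log^4N)$ stored subsets. This
  proves (i).

  For (ii) we group by the edges of both $I$ and $J$, and use eight levels. This
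  gives the valid candidates as a union of $O(\log^8N)$ stored subsets. Consider
  such a subset $C$. Now only the points $u,v\in P$ of each candidate matter, so
  we remove duplicates. For each $v$, take the points $u$ paired with it in $C$,
  and build their Euclidean Voronoi diagram with additive weights $d(u,v)$. It
  has linear size~\cite{fortune}, so the vertical decompositions of all these
  diagrams have $O(|C|)$ cells in total. Label each cell by its pair $(u,v)$.
  For every $v$, the best partner $u$ is given by the cell that contains $s$.

  We apply Lemma~\ref{lem:filter} a ninth time, to these cells and the point
  $s$. The cells in a resulting subset $C'$ have a point in common, so they come
  from different diagrams, and $|C'|\le k$. We store their pairs in the
  structure of Lemma~\ref{lem:envelope}, using
  $O(|C'|^{4+\eps})=O(k^2|C'|^{2+\eps})$ space. Summing over the nine levels
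  gives $O(k^2N^{2+\eps})$ space. By Lemma~\ref{lem:few} this is $O(b^{6+\eps})$,
  after rescaling $\eps$.
\end{proof}

\section{Querying a channel}
\label{sec:query}

We now describe how to search $\Sigma$ for a query with $s\in R$ and $t\in R'$.
If $s$ has no exit on $\alpha$, or $t$ has none on $\beta$, then $\Sigma$ does
not carry the query and we stop. The time bounds in this section hold for all
queries. Statements about $x^*$, $y^*$, and $\gamma^*$ assume that $\Sigma$
carries the query.

\subsection{Deciding on which side a vertex lies}

Let $d_R$ be the geodesic distance in the union of the free triangles of $R$. A
\emph{route} from $s$ to a vertex $z$ of $\Sigma$ consists of a path in this
union from $s$ to a point $x\in\alpha$, followed by a path in $\Sigma$ from $x$
to $z$. Let $x_s(z)$ be the point $x$ of a shortest route, so that it minimizes
$d_R(s,x)+D(x,z)$. The first vertex on this route is its \emph{anchor}. We define
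$y_t(z)\in\beta$ in the same way from $t$ and $R'$. The following lemma is a
variant of the standard bound on shortest path maps. We prove it in
Appendix~\ref{app:maps}.

\begin{lemma}
  \label{lem:maps}
  With $O(n^2)$ space we can find $x_s(z)$, its anchor, and $y_t(z)$ in
  $O(\log n)$ time, for any query and any vertex $z$ of $\Sigma$.
\end{lemma}

\begin{lemma}
  \label{lem:side}
  If $x_s(z)<x^*$ then $z$ is left of $\gamma^*$, and if $x_s(z)>x^*$ then $z$
  is right of $\gamma^*$. The same holds for $y_t(z)$ and $y^*$. If $x_s(z)=x^*$
  then the anchor is $u^*$.
\end{lemma}

\begin{proof}
  Let $x=x_s(z)$, and let $\eta$ be the part of the route in $\Sigma$. Suppose
  that $\eta$ meets $\gamma^*$ in a point $w$. Since the route is shortest,
  $d_R(s,x)+D(x,w)\le|sx^*|+D(x^*,w)$. So following the route to $w$, then
  $\gamma^*$, and then $y^*t$ gives a shortest path from $s$ to $t$ in $P$. This
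  path begins with $su^*$, which first meets $\partial R$ at $x^*$ and leaves
  $R$ there. Hence $x=x^*$. So if $x\ne x^*$, then $\eta$ avoids $\gamma^*$, and
  $z$ is on the same side of $\gamma^*$ as $x$. The proof for $y_t(z)$ is
  symmetric.

  Now let $x=x^*$. The point $s$ sees a neighborhood of $x^*$ on $\alpha$, so a
  route that bends at $x^*$ can be shortened. The route therefore continues
  straight to $u^*$.
\end{proof}

\subsection{Finding the pseudo-trapezoids}

For the vertex $z$ of every sampled test, we compute $x_s(z)$ and probe the
anchor. If some $x_s(z)$ equals $x^*$, then we have probed $u^*$ and found
$d(s,t)$. For the correctness of the remaining steps we may thus assume that this
does not happen.

\begin{lemma}
  \label{lem:slots}
  In $O((m+r)\polylog n)$ time we can compute disjoint open segments
  $X_1<\dots<X_\ell$ on $\alpha$, each within an exit of $s$, and
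  pseudo-trapezoids $\nabla_1,\dots,\nabla_\ell$, such that $x^*\in X_i$ and
  $(x^*,y^*)\in\nabla_i$ for some $i$.
\end{lemma}

\begin{proof}
  For $x\in\alpha$, let $A(x)$ consist of the first sentinel and of the sampled
  tests whose vertex $z$ has $x_s(z)<x$. Let $B(x)$ be the rest of the sample.
  By Lemma~\ref{lem:side}, the sampled tests that hold at $(x^*,y^*)$ are
  exactly those in $A(x^*)$.

  Let $p(x)$ be the last test of $A(x)$ under $\prec_x$, and let $q(x)$ be the
  first test of $B(x)$. Each test belongs to $A(x)$ for $x$ in one interval, and
  to $B(x)$ for $x$ in another. By (O2), the successive values of $p$ and of $q$
  thus form Davenport--Schinzel sequences of order at most five, which have
  length $O(m\log m)$. We compute them with the divide and conquer algorithm for
  envelopes~\cite{sa}. That algorithm only needs to know where two given tests
  swap, and we have stored this.

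  Cut $\alpha$ wherever $p$ or $q$ changes, at the points $x_s(z)$, and at the
  endpoints of the exits. Cut each resulting interval at the at most three swaps
  of its $p$ and $q$. We keep the open intervals that lie in an exit and have
  $p\prec_xq$. On such an interval $A(x)$ is fixed and precedes all of $B(x)$.
  So the interval lies within the range of a single pseudo-trapezoid with floor
  $p$ and ceiling $q$, which we find by binary search.

  By our assumption, and since the query is generic, we do not cut at $x^*$. At
  $(x^*,y^*)$ the test $p(x^*)$ holds and $q(x^*)$ fails. By (O1) we keep the
  interval that contains $x^*$, and its pseudo-trapezoid contains $(x^*,y^*)$.
\end{proof}

\subsection{Matching the exits}

To use Lemma~\ref{lem:block} we also have to supply the exit of $t$ that
contains $y^*$. Trying every exit for every $X_i$ would be too slow, so we first
narrow down the choice.

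\begin{lemma}
  \label{lem:match}
  In $O((\ell+r)\polylog n)$ time we can compute $O(\ell+r)$ pairs $(i,Y)$, where
  $Y$ is an exit of $t$ on $\beta$, such that one of them has $x^*\in X_i$ and
  $y^*\in Y$.
\end{lemma}

\begin{proof}
  For each $i$ we ask for an $X_i$-valid candidate of $\nabla_i$, and discard
  $X_i$ if there is none. The segment that contains $x^*$ is kept, because the
  candidate of $\gamma^*$ is valid for it. Renumber the remaining segments. Let
  $u_i$ be the first vertex of the candidate found for $X_i$, let $x_i\in X_i$
  be the point where $su_i$ leaves $R$, and let $y_i=y_t(u_i)$.

  Suppose that $x^*\in X_i$ and $j<i$. The segment $x_ju_j$ is a path in
  $\Sigma$, and we claim that it avoids $\gamma^*$. If they had a common point
  $w$, then $s$ would see $w$ through $x_j$. So $sw$ would be the only shortest
  path from $s$ to $w$ in $P$. But $sx^*$ followed by a part of $\gamma^*$ is
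  also such a path, and it first meets $\partial R$ at $x^*\ne x_j$. This proves
  the claim. Since $x_j<x^*$, the vertex $u_j$ is left of $\gamma^*$, and
  Lemma~\ref{lem:side} gives $y_j\le y^*$. Symmetrically, $y_j\ge y^*$ for $j>i$.
  Hence $y^*$ lies in
  \[ W_i=\Bigl[\,\max_{j<i}y_j,\ \min_{j>i}y_j\Bigr], \]
  where an empty maximum or minimum stands for the corresponding end of $\beta$.

  We report all pairs $(i,Y)$ for which $Y$ meets $W_i$. The interval $W_i$ ends
  at or before $y_{i+1}$, and all intervals from $W_{i+2}$ onward start at or
  after it. So the non-empty intervals with even index are sorted and have
  disjoint interiors, and so do those with odd index. Merging both lists with
  the sorted list of exits produces $O(\ell+r)$ pairs.
\end{proof}

For each pair $(i,Y)$ we query $\nabla_i$ with $X_i$ and $Y$, using
Lemma~\ref{lem:block}(ii). We return the least value found by these queries and
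by the probes.

\begin{theorem}
  \label{thm:channel}
  A channel can be stored in $O(n^2b^{4+\eps}\log^2n)$ space so that a query
  takes $O((n/b)\polylog n)$ time. The query returns $\infty$ or the length of a
  path from $s$ to $t$ in $P$. If the channel carries the query, it returns
  $d(s,t)$.
\end{theorem}

\begin{proof}
  We have $m=O((n/b)\log n)$ and $r=O(n/b)$. The $O(m^2)$ structures of
  Lemma~\ref{lem:block} dominate the space. The query time follows from
  Lemmas~\ref{lem:block}, \ref{lem:maps}, \ref{lem:slots}, and~\ref{lem:match}.
  Every probe and every valid candidate gives the length of a path.

  Suppose that the channel carries the query, and that we do not probe $u^*$.
  Then some pair $(i,Y)$ has $x^*\in X_i$, $y^*\in Y$, and
  $(x^*,y^*)\in\nabla_i$. By Lemma~\ref{lem:lift} the path $\gamma^*$ is proper,
  so its candidate is stored with $\nabla_i$. This candidate is $X_i$-valid and
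  $Y$-valid, and its value is $|su^*|+d(u^*,v^*)+|v^*t|=d(s,t)$.
\end{proof}

\section{Putting the parts together}
\label{sec:together}

The complete data structure consists of the tools from
Section~\ref{sec:overview}, a point location structure~\cite{kirkpatrick} for
the triangulation, and the structure of Theorem~\ref{thm:channel} for every
channel of every ordered pair of pieces.

\begin{repeattheorem}{thm:main}
  Let $P$ be a polygonal domain with $n$ vertices, and let $1\le b\le n$. There
  is a data structure of size $O(n^2b^{6+\eps}\log^2n)$ that reports $d(s,t)$
  for any $s,t\in P$ in $O((n/b)\polylog n)$ worst-case time. A shortest path
  can be reported in additional time linear in its number of edges. The data
  structure can be built in expected polynomial time.
\end{repeattheorem}

\begin{proof}
  There are $O(b^2)$ channels, so the space bound follows from
  Theorem~\ref{thm:channel}. If $s$ sees $t$ we return $|st|$. Otherwise we find
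  the pieces $R\ni s$ and $R'\ni t$, probe their $O(n/b)$ vertices, query the
  $O(1)$ channels from $R$ to $R'$, and return the least value. No value is
  smaller than $d(s,t)$. If the query is not hard, one of the probes gives
  $d(s,t)$. If it is hard, then by Lemma~\ref{lem:lift} one of the channels
  does. In both cases we learn a vertex on a shortest path, and we read off the
  path from the shortest path map of that vertex.

  It remains to bound the preprocessing time. In a channel, a path
  $\gamma(x,y)$ is described by its first and last vertices, if it has any, and by
  the edges that its first and last segments cross. There are polynomially many
  such descriptions. Each gives a length function of constant complexity on a
  part of $\alpha\times\beta$ that is bounded by polynomially many
  constant-degree curves. We compute the arrangement of these curves and of the
  curves on which two lengths agree. From it we read off all signs, the orders
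  $\prec_x$, and the candidates. Every random choice that we make succeeds with
  constant probability and can be verified in polynomial time, and all other
  parts of the structure can be built in polynomial time.
\end{proof}

Taking $b$ to be a sufficiently large power of $\log n$ gives $O(n^2\polylog n)$
space and $O(n/\log^cn)$ query time. Taking $b=n^\delta$ gives the trade-off
stated in Section~\ref{sec:intro}.

\section{An obstacle to using less space}
\label{sec:barrier}

Let $A,B\subseteq\{1,\dots,U\}$ be sets of size $n$. A \emph{line query} consists
of integers $1\le p,q\le U$ and $|c|\le U^2$, and asks whether $px-qy+c=0$ for
some $(x,y)\in A\times B$. Merging two sorted lists answers it in $O(n)$ time.
Range searching on the $n^2$ points with $S\ge n^2$ space takes about
$n^2/\sqrt S$ time~\cite{matousek}. We know of no method for general $U$ that is
polynomially faster than merging and uses $O(n^2)$ space. The next theorem shows
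that a two-point structure with these bounds would give one. It is a reduction,
and not an unconditional lower bound.

\begin{theorem}
  \label{thm:barrier}
  For any such $A$ and $B$ there is a polygonal domain with $O(n)$ vertices in
  which every line query can be answered by one two-point query and $O(1)$
  arithmetic operations.
\end{theorem}

\begin{proof}
  We may assume that $U$ is large. Let $W=U^7$. Take a large box, and split it
  into three convex chambers by two vertical walls, which occupy the horizontal
  ranges $[-1,0]$ and $[W,W+1]$. For each $x\in A$ we cut a thin V-shaped tunnel
  of length $6/5-x^2/(2W)$ through the first wall, with both ends at height $x$.
  We do the same in the second wall for each $y\in B$. The tunnels dip by less
  than $1/2$, so they are disjoint. We make them so thin that their width
  changes distances by $O(W^{-3})$.

  Given $p$, $q$, and $c$, let $\lambda=p/q$ and $\mu=c/q$, and query with
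  \[ s=(-1-W/\lambda,\,-\mu/\lambda),\qquad t=(W+1+W\lambda,\,\mu). \]
  The chambers are convex, so a shortest path uses one tunnel $x$ of the first
  wall and one tunnel $y$ of the second. Let $L_0=W/\lambda+W+W\lambda+12/5$.
  From $\sqrt{a^2+g^2}=a+g^2/(2a)+O(g^4/a^3)$ we get that, up to an error of
  $O(U^{11}/W^3)$, the path through $x$ and $y$ has length
  \[
    L_0+\frac{\lambda(x+\mu/\lambda)^2-x^2+(x-y)^2-y^2+(y-\mu)^2/\lambda}{2W}
    = L_0+\frac{c^2+(px-qy+c)^2}{2Wpq}.
  \]
  A non-zero value of $px-qy+c$ adds at least $1/(2WU^2)$ to this length, which
  exceeds the error by a factor $\Omega(U)$. So the line contains a point of
  $A\times B$ if and only if $d(s,t)<L_0+(c^2+1/2)/(2Wpq)$.
\end{proof}

\appendix

\section{Storing the shortest routes}
\label{app:maps}

We prove Lemma~\ref{lem:maps}. By symmetry it suffices to fix a vertex $z$ of
$\Sigma$, and to give a structure of size $O(n)$ that finds $x_s(z)$ and the
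anchor.

Glue the free triangles of $R$ to $\Sigma$ along $\alpha$. The branch $\alpha$ is
a shortest path in $P$, and it lies in the free space of $\Sigma$. So the part of
any path between its first and last points on $\alpha$ can be replaced by a part
of $\alpha$ without increasing its length. Shortest routes are therefore
shortest paths in the glued space, and they bend only at vertices.

\subparagraph{Subdividing $\alpha$.} Label each non-vertex point $x\in\alpha$ by
the first vertex on the canonical path from $x$ to $z$ in $\Sigma$. Suppose that
points $x_1<x_2<x_3<x_4$ have labels $w,w',w,w'$ with $w\ne w'$. The curves
$x_1wx_3$ and $x_2w'x_4$ have interleaved endpoints on the boundary of a disk, so
they meet. Canonical paths to $z$ coincide from any common point onward, which
forces $w=w'$. So the labels form a Davenport--Schinzel sequence of order two.
Cutting $\alpha$ at its vertices and wherever the label changes thus gives $O(n)$
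segments.

\subparagraph{Subdividing $R$.} We use these segments and the vertices of $R$ as
sites. Consider a generic point $s$ in a free triangle of $R$ from which a route
exists. If its shortest route reaches a vertex before it leaves $R$, we assign
$s$ to the first such vertex. Otherwise we assign $s$ to the segment through
which the route leaves $R$. A point that lies on the route strictly between $s$
and its site can only continue along the same line, since a shortest route cannot
bend there. So it is assigned to the same site.

Hence we get $O(n)$ regions with disjoint interiors, each of which forms a
connected set together with its site. Within a region the anchor $w$ is fixed,
and the length of the route is $|sw|$ plus a constant. So the regions are bounded
by segments and hyperbolic arcs. Counting the $O(r)$ boundary edges as further
regions, Euler's formula shows that the subdivision has $O(n)$ edges, just as for
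an ordinary shortest path map~\cite{hs}.

We preprocess this subdivision for point location. A region whose site is a
vertex stores that vertex, and the point of $\alpha$ used by a shortest route
from it. A region whose site is a segment stores the segment and its label $w$,
and $x_s(z)$ is the intersection of this segment with $sw$. A query takes
$O(\log n)$ time. Summing over all $z$ gives $O(n^2)$ space. \qed

\end{document}
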